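\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=red,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\title[Regularity of stationary sets]{Regularity of stationary sets of the level set mean curvature flow with a forcing term}
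\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level set mean curvature flow with constant forcing in a closed Riemannian manifold of dimension at most seven. We prove that a critical set of finite perimeter starts to move instantly if its boundary has a singular point. Nothing is assumed about the singularity. In particular, every singular minimal boundary fattens. As a consequence, the stationary sets of finite perimeter are exactly the sets bounded by a smooth embedded hypersurface whose mean curvature equals the forcing.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the equilibria of the mean curvature flow with a constant forcing term $\Lambda \in \R$. A family of sets $(E_t)_{t \geq 0}$ in a Riemannian manifold $N$ solves this flow if its outer normal velocity and its mean curvature are related by
\begin{equation}\label{flow}
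V_t = -H_{E_t} + \Lambda .
\end{equation}
For rough initial sets one needs a weak solution, such as the flat flow \cite{ATW,LS} or the level set flow \cite{CGG,ES,Ilm92}. The latter provides a smallest evolution $E_t^-$ and a largest evolution $E_t^+$, and one speaks of \emph{fattening} when $E_t^+\setminus E_t^-$ has interior. The natural candidates for equilibria are the \emph{critical} sets, that is, the sets of finite perimeter whose distributional mean curvature is $\Lambda$. Their boundaries may be singular, and the question is which of them really stay at rest.

For bounded sets in $\R^n$ the answer is known. By Delgadino and Maggi \cite{DM} the critical sets are unions of equal balls, so the only singularity is a point of tangency. Tangent balls fatten under the level set flow \cite{BP,GK}. They are also joined at once by every flat flow, as was shown by Fusco, Julin and Morini \cite{FJM} in the plane and by Julin and Niinikoski \cite{JN} in all dimensions. Thus the flow discards precisely the singular critical sets.

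In a general manifold, or already in a flat torus, there is no classification to start from. Sheets may cross, necks may accumulate, and tangent cones may have multiplicity and are not known to be unique. The existing instability results concern special singularities. Non-minimizing minimal cones move, by the work of Ding \cite{Ding} and Wang \cite{Wang}, and the flow from isolated conical singularities is described in \cite{CDS}. Stuvard and Tonegawa \cite{ST} proposed that dynamical stability should rule out bad singularities of minimal hypersurfaces. For the problem with fixed boundary they constructed a non-static Brakke flow when the surface converges to a multiple plane at a suitable rate. Motegi \cite{Mot} recently gave another sufficient condition, again a smallness hypothesis. Our main theorem needs no hypothesis on the singular point.

\begin{theorem}\label{thm1}
Let $N$ be a closed Riemannian manifold of dimension $2\leq n \leq 7$, let $\Lambda \geq 0$ and let $E \subset N$ be critical. Let $\Gamma_0$ be a connected component of $\pa E$ which contains a singular point. Then there are $C, t_0>0$ such that
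\[
\big\{x \in N : \dist(x,\Gamma_0) < e^{-C/t^5}\big\} \subset E_t^+ \qquad \text{for every } t \in (0,t_0).
\]
If $\Lambda=0$, this neighborhood of $\Gamma_0$ lies in $E_t^+\setminus E_t^-$, so the flow fattens instantly.
\end{theorem}

The case $\Lambda<0$ reduces to this one by passing to the complement. We obtain a complete description of the equilibria.

\begin{theorem}\label{thm2}
Let $N$ be as above and $\Lambda\in\R$. A set of finite perimeter $E\subset N$ is stationary for the level set flow of \eqref{flow} (see Definition \ref{statdef}) if and only if $\pa E$ is a smooth embedded hypersurface with $H_E=\Lambda$.
\end{theorem}

For Brakke flows the result reads as follows.

\begin{corollary}\label{cor}
Let $N$ be as above and let $E$ be critical with $\Lambda=0$. If $\pa E$ has a singular point, there is an integral Brakke flow $(\mu_t)_{t\ge0}$ with $\lim_{t\to0}\mu_t=\mu_0=\Ha^{n-1}\llcorner\pa E$ and $\mu_t(N)<\mu_0(N)$ for all $t>0$.
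\end{corollary}

Note that every smooth critical set is stationary, however large its Morse index. So Theorem \ref{thm2} is a regularity theorem with no assumption on the second variation, in contrast with \cite{SS,Wic}. The bound on the dimension is the natural one, since the Simons cone in $\R^8$ does not move. Our notion of stationarity is a priori stronger than the one in \cite{FJM,JN}, which involves only flat flows. We do not know whether the two agree in general.

Let us describe the proof of Theorem \ref{thm1}. We show that an outward perturbation of size $\eps$ grows to size $\eps^{3/4}$, along all of $\Gamma_0$, in time $C|\log\eps|^{-1/5}$. When this is iterated the times are summable, so the set moves even without a perturbation. The perturbed flow is monotone, and its speed is a positive solution of the linearized equation whose logarithm is of order $|\log \eps|$. We deduce that the flow is almost stable at scales which are negative powers of $|\log\eps|$. The main point is that, if the flow has hardly moved, it then contains a smooth sheet, and this sheet forces $\pa E$ itself to be smooth. Hence the perturbation grows near the singular set, and Harnack type estimates spread the growth over $\Gamma_0$.

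Several tools are borrowed. We use the elliptic regularization of \cite{ES,Ilm94}, with a damping term in the spirit of \cite{HH}, and the one-sided minimization from White's theory of mean convex flows \cite{Wh00}. The tilt function in Section \ref{sec:proof} is the one used in \cite{SS,Bel}, and Step 4 of Proposition \ref{key} is a quantitative form of the splitting in \cite{SW}.

\section{Notation and preliminary results}

From now on $N$ is a closed manifold of dimension $2\le n\le 7$. For a set of finite perimeter $E$ we choose the representative with $\Gamma:=\pa E=\overline{\pa^*E}$ and assume $\Gamma\neq\emptyset$. We write $\nu_E$ for the outer normal, $d=\dist(\cdot,E)$ and $K_s=\{d\le s\}$. The signed distance $\bar d$ is negative in $E$. Small balls have positive mean curvature, and $A$ denotes the second fundamental form. The letters $c$ and $C$ stand for positive constants which depend only on $N$, $\Lambda$ and $E$.

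The set $E$ is \emph{critical} if for every $C^1$ vector field $X$
\begin{equation}\label{critical}
\int_{\pa^*E}\Div_\tau X\,\d\Ha^{n-1}=\Lambda\int_{\pa^*E}\la X,\nu_E\ra\,\d\Ha^{n-1}.
\end{equation}
We recall some properties of a critical set with $\Lambda\ge0$, and refer to \cite{Sim} for the theory of varifolds. The monotonicity formula gives
\begin{equation}\label{density}
cr^{n-1}\le \Ha^{n-1}(\Gamma\cap B_r(x))\le Cr^{n-1}\qquad\text{for } x\in\Gamma,\ r\le 1,
\end{equation}
and $\Ha^{n-1}(\Gamma\setminus\pa^*E)=0$. The lower bound holds for each open and closed part of $\Gamma$, so $\Gamma$ has finitely many components. By Allard's theorem $\pa^*E$ is the set of points near which $\Gamma$ is a smooth embedded hypersurface. The remaining points are called \emph{singular}. The Minkowski content of $\Gamma$ equals $P(E)$ by \cite[Theorem 2.104]{AFP}. With the coarea formula and lower semicontinuity this gives
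\begin{equation}\label{mink}
\liminf_{s\to0}P(K_s)=P(E).
\end{equation}
Finally, the maximum principle for varifolds \cite{Wh10} says the following for a smooth open set $B$:
\begin{equation}\label{maxp}
\text{if } x\in\pa B\cap\Gamma \text{ and } B\cap\Gamma=\emptyset \text{ near } x, \text{ then } H_B(x)\ge-\Lambda .
\end{equation}

We need a substitute for translations. Let $x,y\in N$ be at a small distance $s>0$. Let $e$ be the direction at $x$ of the geodesic to $y$, and $\Pi$ the parallel transport along it. By the second variation of length, for $C$ large the local diffeomorphism $T(\exp_x\xi)=\exp_y\Pi(\xi-Cs|\xi|^2e)$ moves no point near $x$ by more than $s$. If $B$ has outer normal $e$ at $x$, then
\begin{equation}\label{transl}
H_{T(B)}(y)\le H_B(x)+Cs,
\end{equation}
and $T$ preserves the normal velocity at $x$ if $B$ depends on time.

\begin{lemma}\label{lapl}
Assume \eqref{maxp}, and let a smooth function $\varphi$ touch $d$ from below at a point $x$ with $0<d(x)<c$. Then at $x$ we have $|\nabla\varphi|=1$, $\nabla^2\varphi(\nabla\varphi,\nabla\varphi)\le0$ and $H_{\{\varphi<\varphi(x)\}}\le\Lambda+Cd$. In particular, $\Delta d\le\Lambda+Cd$ in $\{0<d<c\}$ in the sense of distributions.
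\end{lemma}

\begin{proof}
The first two claims hold because $d$ is $1$-Lipschitz and is affine along the geodesic from $x$ to a nearest point $y\in\Gamma$. For the third, apply \eqref{maxp} to $T(\{\varphi>\varphi(x)\})$ and use \eqref{transl}. Thus $\Delta d\le \Lambda+Cd$ in the viscosity sense, which is equivalent to the distributional sense.
\end{proof}

The restriction on the dimension comes from the following results. Here \emph{stable} means that $\int|A|^2\phi^2\le\int|\nabla\phi|^2$ for all compactly supported $\phi$.

\begin{theorem}\label{stable}
\begin{itemize}
\item[(i)] \cite{SSY,Bel} A complete, connected, two-sided, stable minimal immersed hypersurface in $\R^n$, $n\le7$, with Euclidean area growth is a hyperplane.
\item[(ii)] \cite{Wic} Let $\W$ be a stationary integral $n$-varifold in $\R^{n+1}$, $2\le n\le 7$, with stable regular part. Assume that there is no point near which its support consists of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Then its singular set is discrete.
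\end{itemize}
\end{theorem}

The slicing argument in the next lemma goes back to \cite{SS,TW}.

\begin{lemma}\label{planes}
Let $\W$ be a stationary integral $n$-varifold in $\R^{n+1}$ which is invariant under translations in one direction and satisfies $\|\W\|(B_r)\le Cr^n$ for all balls. Assume that for every $\phi\in C_c^\infty(\R^{n+1})$ there are smooth properly embedded hypersurfaces $\Sigma_j$ which converge to $\W$ near the support of $\phi$, as varifolds and in the Hausdorff sense, with
\[
\limsup_{j\to\infty}\int_{\Sigma_j}|A|^2\phi^2-|\nabla\phi|^2\le0 .
\]
Then the support of $\W$ is a finite union of parallel hyperplanes.
\end{lemma}

\begin{proof}
The regular part is stable by the lower semicontinuity of $\int|A|^2\phi^2$, see \cite{Hut}. Suppose that three or more sheets meet along a common boundary $J$. Their tangent half-planes are distinct by the Hopf lemma. Take $\phi=1$ near a piece of $J$, and let $\lambda$ be a weak limit of $|A|^2\Ha^n\llcorner\Sigma_j$ there. At $\Ha^{n-1}$-almost every point of $J$ we have $\lambda(B_r)=O(r^{n-1})$. We blow up at such a point and use the Cauchy--Schwarz inequality. This gives hypersurfaces, again called $\Sigma_j$, with $\int_{\Sigma_j}|A|\to0$, which converge in $B_1^2\times B_1^{n-1}$ to $Y\times\R^{n-1}$. Here $Y$ is a union of at least three rays with multiplicities.

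By the coarea formula, for $b\in B_1^{n-1}$ outside a set of measure $o(1)$, the slice $\Sigma_j^b=\Sigma_j\cap(B_1^2\times\{b\})$ is an embedded curve of total curvature $o(1)$. Let $\nu^P$ be the component of the normal $\nu$ in $\R^2$. Let $\chi\ge0$ be a bump function on $\R^2$ at the midpoint of one ray, and put $m(b)=\int_{\Sigma_j^b}\chi|\nu^P|$. The divergence theorem for the tangent fields $\chi(|\nu^P|^2\pa_{b_i}-\la\nu,\pa_{b_i}\ra\nu^P)$ shows that the total variation of $m$ is at most $C\int_{\Sigma_j}|A|+|\nu-\nu^P|=o(1)$. The mean of $m$ is bounded below, so $m>0$ outside a set of measure $o(1)$. Hence some slices of vanishing total curvature pass near the midpoints of two non-parallel rays. Such a slice stays close to $Y$, so it contains arcs close to two different diameters of $B_1^2$. These arcs cross, which contradicts embeddedness.

By Theorem \ref{stable} (ii) and the invariance, $\W$ is smooth. Its cross section in $\R^n$ is stable, and Theorem \ref{stable} (i) finishes the proof.
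\end{proof}

We also use two standard facts about a sequence of smooth flows whose forcing terms tend to zero, in metrics which converge to the Euclidean one. First, if the area measures converge to a limit independent of time, then by Huisken's monotonicity formula \cite{Hui} the hypersurfaces converge locally in the Hausdorff sense. Second, if the limit measures are bounded by the area measure of a hyperplane, then by White's regularity theorem \cite{Wh05} the flows converge smoothly to that hyperplane or disappear. Both hold away from the initial time.

\section{Level set flows with forcing and stationary sets}

Let $v$ be the viscosity solution of
\begin{equation}\label{levelset}
\pa_tv=|\nabla v|\Big(\Div\frac{\nabla v}{|\nabla v|}-\Lambda\Big),\qquad v(\cdot,0)=\bar d ,
\end{equation}
and set $E_t^-=\{v(\cdot,t)<0\}$ and $E_t^+=\{v(\cdot,t)\le0\}$. For existence, comparison and consistency with smooth flows we refer to \cite{CGG,ES}, and to \cite{Ilm92} for manifolds, where the first order term $\Lambda|\nabla v|$ causes no change.

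\begin{definition}\label{statdef}
A set of finite perimeter $E$ is \emph{stationary} if $|E_t^+\Delta E|=|E_t^-\Delta E|=0$ for all $t\ge0$.
\end{definition}

The following is the level set counterpart of an energy argument in \cite{FJM,JN}.

\begin{lemma}\label{statlemma}
Every stationary set is critical.
\end{lemma}

\begin{proof}
By mollification we find smooth $v_j^0:N\to[0,1]$ which agree with $1-\chi_E$ on $\{|\bar d|>1/j\}$ and satisfy $\int|\nabla v_j^0|\to P(E)$. By comparison and stationarity, the viscosity solutions with these initial data converge in $L^1$ to $1-\chi_E$ at every time. Let $v_j$ be the smooth solution of
\[
\pa_tv_j=W_j(\Div\nu_j-\Lambda),\qquad W_j=\sqrt{\sigma_j^2+|\nabla v_j|^2},\quad \nu_j=\nabla v_j/W_j,
\]
with datum $v_j^0$. As in \cite{ES}, we may choose $\sigma_j\to0$ so that $v_j$ is within $1/j$ of the viscosity solution for $t\le1$. We have
\[
\frac{\d}{\d t}\int_N W_j+\Lambda v_j=-\int_NW_j(\Div\nu_j-\Lambda)^2 .
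\]
By lower semicontinuity, $\int W_j\to P(E)$ for every $t\le1$ and the total dissipation tends to zero. So for some $t$ the right hand side tends to zero along a subsequence. At this time we use the identity
\[
\int_NW_j\big(\Div X-\la\nabla_{\nu_j}X,\nu_j\ra\big)=\int_N\Div\nu_j\,\la X,\nabla v_j\ra .
\]
By Reshetnyak's continuity theorem its limit is \eqref{critical}.
\end{proof}

Theorem \ref{thm2} now follows from Theorem \ref{thm1}. A smooth critical set is a classical solution and hence stationary. Conversely, a stationary set is critical by Lemma \ref{statlemma}, and we may assume $\Lambda\ge0$. A singular point would give $|E_t^+\setminus E|>0$ for small $t>0$.

To deduce Corollary \ref{cor}, choose $s_j\to0$ with $P(K_{s_j})\to P(E)$. By \cite[Sections 8, 10 and 11]{Ilm94} there are integral Brakke flows $\mu_t^j$ starting from $\pa^*K_{s_j}$ and supported in $\{v=s_j\}$. They come with sets $F^j_t$ which are uniformly H\"older continuous in $L^1$, with $F^j_0=K_{s_j}$ and $|D\chi_{F_t^j}|\le\mu^j_t$. In particular $F_t^j\supset E_t^+$ up to a null set. Let $\mu_t$ and $F_t$ be subsequential limits. Brakke's inequality and $F_t\to E$ give $\mu_t\to\mu_0$ as $t\to 0$. If $\mu_t(N)=\mu_0(N)$ for some $t>0$, then Brakke's inequality gives $\mu_s\le\mu_0$ for $s\le t$. Then $F_s$ is a union of components of $N\setminus\Gamma$, and $F_s=E$ by continuity. This contradicts Theorem \ref{thm1}.

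\medskip

In the rest of the paper $\Lambda$, $E$ and $\Gamma_0$ are as in Theorem \ref{thm1}. We fix a small $r_1>0$, less than a third of the distance between any two components of $\Gamma$, and put $\U=\{\dist(\cdot,\Gamma_0)\le r_1\}$. For $a>0$ consider $Z_t=\{v(\cdot,t)\ge a\}$. We use two properties of these sets. First, let $B_t$ be a smooth family of open sets which is disjoint from $Z_t$ near $y$ for $t\le t'$, where $t'>0$ and $y\in\pa B_{t'}\cap Z_{t'}$. Then
\begin{equation}\label{avoid}
V\ge-H_{B_{t'}}+\Lambda\qquad\text{at } y .
\end{equation}
Second, by Lemma \ref{lapl} the sets $\{d\le se^{-Ct}\}$ are inner barriers, and a small $s$ may be chosen separately near each component of $\Gamma$. Hence $Z_t\cap\overline E=\emptyset$ and
\begin{equation}\label{distmono}
t\mapsto e^{Ct}\min\{\dist(Z_t,\Gamma_0),r_1\}\quad\text{is non-decreasing.}
\end{equation}

\section{The approximate flow}

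For small $\eps>0$ we set
\[
L=\log(1/\eps),\qquad \tau=L^{-1/5},\qquad\sigma=\eps^2,\qquad f=\Lambda+3\eps .
\]
All statements below are for $\eps$ sufficiently small. We first replace $E$ by a regular set, using one step of a minimizing movement scheme.

\begin{lemma}\label{lemG}
There is a closed $C^{2,\alpha}$ set $G\subset K_\eps$ which contains a neighborhood of $\overline E$, has $H_G\le\Lambda+\eps$, and satisfies for all Lipschitz $\phi\ge0$
\begin{equation}\label{areaG}
\int_{\pa G}\phi\le\int_\Gamma\phi+\int_{G\setminus E}|\nabla\phi|+f\phi .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<s<s_1=\eps^4/2$ and let $G$ minimize $P(F)+\int_F(\eps^{-3}d-\Lambda-\eps)$ among the sets $F\supset K_s$. For almost every $s'\in(s,s_1)$, minimality and Lemma \ref{lapl} give
\[
(\Lambda+\eps/2)|K_{s'}\setminus G|\le P(G\cup K_{s'})-P(G)\le(\Lambda+Cs_1)|K_{s'}\setminus G| .
\]
Thus $G\supset K_{s_1}$, and the same $G$ is a minimizer for every $s<s_1$. The constraint is not active and $n\le7$, so $\pa G$ is $C^{2,\alpha}$ with $H_G=\Lambda+\eps-\eps^{-3}d$. The density argument of \cite[Lemma 2.1]{LS} gives $d\le C\eps^{3/2}$ on $G$. Finally, compare $G$ with $K_s\cup(G\cap\{\phi\le\lambda\})$ and integrate in $\lambda$. This gives \eqref{areaG} with $\pa^*K_s$ in place of $\Gamma$, and we let $s\to0$ using \eqref{mink}.
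\end{proof}

Let $\zeta$ be smooth and non-decreasing, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1/\sigma$ on $[2,\infty)$. We consider the problem
\begin{equation}\label{eqn}
\Div\frac{\nabla u}{W}+\frac1W=f+\zeta(u)\ \text{ in } N\setminus G,\qquad u=0\ \text{ on } G,\qquad W=\sqrt{\sigma^2+|\nabla u|^2}.
\end{equation}
On $N\times\R$ put $\hat u(x,z)=u(x)-\sigma z$. Outside $G\times\R$ we define
\[
\Sigma_t=\{\hat u=t\},\qquad h=1/W,\qquad \nu=h\nabla\hat u,\qquad w=\log h .
\]
The hypersurfaces $\Sigma_t$ are $n$-dimensional and move in the direction $\nu$ with speed $h$. Their mean curvature is $H=\Div\nu=f+\zeta(u)-h$. So where $0<u\le1$ they form a smooth monotone solution of \eqref{flow} with forcing $f$. Writing $\Box=\pa_t-\Delta_{\Sigma_t}$, we have there
\begin{equation}\label{jacobi}
\Box h=(|A|^2+\Ric(\nu,\nu))h,\qquad \Box w=|A|^2+\Ric(\nu,\nu)+|\nabla w|^2 .
\end{equation}

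\begin{lemma}\label{lemu}
Problem \eqref{eqn} has a solution, which is smooth and positive in $N\setminus G$. With $d_G=\dist(\cdot,G)$ it satisfies
\begin{equation}\label{bounds}
c\,d_G^2\le u\le Cd_G/\eps,\qquad c\,\eps\le h\le\eps^{-2}.
\end{equation}
If $\phi\ge0$ is Lipschitz with compact support in $\{0<t+\sigma z<1\}$, then
\begin{equation}\label{area}
\int_{\Sigma_t}\phi\le\int_{\Gamma\times\R}\phi+\int_{\{\hat u<t\}\setminus(E\times\R)}|\nabla\phi|+f\phi .
\end{equation}
In particular, $\Ha^n(\Sigma_t\cap B_r)\le Cr^n$ if $r\le1$ and $B_{2r}$ lies in that region.
\end{lemma}

\begin{proof}
We use the continuity method and decrease the constant $f$ from $1/\sigma$, where $u=0$ is a solution, to $\Lambda+3\eps$. Openness follows from $\zeta'\ge0$, so we only need a $C^1$ bound. At interior extrema the equation shows that $0<u<2$ when $f<1/\sigma$. Suppose that $u-Md_G$ has a positive maximum. There $d_G<2/M$, and Lemma \ref{lapl} applied to $G$ gives $f\le\Lambda+\eps+C/M$. This is false when $M$ is a large multiple of $1/\eps$. Hence $u\le Cd_G/\eps$, and $h\ge c\eps$ on $\pa G$.

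The term $\zeta(u)$ adds a non-negative quantity to the right hand sides of \eqref{jacobi}, so $\Box w\ge-C$ everywhere. Since $u=t+\sigma z$ on $\Sigma_t$, we also have $\Box u=1-\sigma^2(f+\zeta)h$, which is at least $1/2$ where $h\le1$. Thus, for $C'$ large, $w+C'u$ has no interior minimum with $h\le1$. This gives $h\ge c\eps$ and proves existence. The bound $h\le1/\sigma$ is trivial.

On a small ball $B_r(x)\subset N\setminus G$ the function $c(r^2-\dist^2(x,\cdot))$ is a strict subsolution, which gives the lower bound for $u$. Finally, \eqref{area} follows from \eqref{areaG} and the divergence theorem for $\phi\nu$ on $\{\hat u<t\}\setminus(G\times\R)$, where $\Div\nu\le f$.
\end{proof}

Next we compare $u$ with the level set flow by doubling the variables.

\begin{lemma}\label{comp}
If $\dist(Z_{t'},\Gamma_0)\ge4\eps$, then $u>7\tau$ on $Z_{t'+14\tau}\cap\U$.
\end{lemma}

\begin{proof}
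We shift time so that $t'=0$. By \eqref{distmono}, $\dist(Z_t,\Gamma_0)\ge2\eps$ for $t\le14\tau$. Let $\Phi(s)=8\tau(s/\eps)^4$. It suffices to show that
\[
\Theta(x,y,t)=u(x)+\Phi(\dist(x,y))-t/2>0\qquad\text{for } x\in\U,\ y\in Z_t,\ 0\le t\le14\tau .
\]
This holds if $x\in G$, since then $\dist(x,y)\ge\eps$. It holds if $x\in\pa\U\setminus G$ by \eqref{bounds}, and it holds for $t=0$. Suppose that $t$ is the first time at which it fails, and let $(x,y)$ minimize $\Theta(\cdot,\cdot,t)$. Then $s=\dist(x,y)<\eps$ and $u(x)\le7\tau$. If $s=0$, then $\nabla u(x)=0$ and $\nabla^2u(x)\ge0$, which contradicts \eqref{eqn}.

So $s>0$. With $e$ the direction from $x$ to $y$, we have $\nabla u(x)=\Phi'(s)e$ and $u_{ee}\ge-\Phi''(s)$. Let $H_0$ be the mean curvature of $\{u<u(x)\}$ at $x$. We apply \eqref{avoid} to the sets $T(\{u<u(x)+(t''-t)/2\})$, $t''\le t$. By \eqref{transl} this gives $1/(2\Phi')\ge-H_0-Cs+\Lambda$. Now \eqref{eqn} yields
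\[
1=fW-\Phi'H_0-\frac{\sigma^2}{W^2}u_{ee}\le\frac12+f\sigma+C\eps\Phi'+\Big(\frac{\sigma}{\Phi'}\Big)^{2/3}\Phi''\le\frac12+C\tau^{1/3},
\]
which is a contradiction.
\end{proof}

We close this section by studying the flow over the regular part of $\Gamma$. Let $D(p,r)$ denote the intrinsic ball in $\pa^*E$, and define
\[
\rho(p)=\sup\{r\le1: D(p,r)\subset\subset\pa^*E \ \text{ and } \ |A|\le1/r \text{ on } D(p,r)\}.
\]
This function is positive and $1$-Lipschitz for the intrinsic distance. For $t>0$ we also define
\begin{align*}
g(p,t)&=\inf\{s>0:u(\exp_p(s\nu_E))\ge t\},\\
g^\pm(p)&=\inf\{s>0:\exp_p(\pm s\nu_E)\in\Gamma\}.
\end{align*}
Thus $g$ is the displacement of the flow and $g^\pm$ are the distances to the neighboring sheets. They are positive and lower semicontinuous, and $g$ is non-decreasing in $t$.

\begin{lemma}\label{harnack}
There is $R>1$, independent of $\eps$, with the following property. Let $R\sigma\le r\le\min\{\rho(p),1/R\}$, $0<a\le r/R$ and $0<t\le1/2$, and assume $g(\cdot,t)\ge a$ on $D(p,r/8)$.
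\begin{itemize}
\item[(i)] Then $g(\cdot,t+r^2)\ge a/R$ on $D(p,r/2)$. The same implication holds for $g^-$, and for $g^+$ if $\Lambda=0$.
\item[(ii)] If $r=\rho(p)$ and $\rho\ge r/2$ on $D(p,Rr)$, then $g(\cdot,t+Rr^2)\ge2a$ on $D(p,r/8)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a small smooth function $\varphi$ touches $g$ from below. Then the normal graph of $\varphi(\cdot,t+\sigma z)$ over $\pa^*E\times\R$ touches $\Sigma_t$ from inside $\{\hat u<t\}$. Hence it satisfies $V\ge-H+\Lambda$ at the contact point. Since $H_E=\Lambda$, this reads
\begin{equation}\label{super}
\pa_t\varphi\ge\Delta\varphi+\sigma^2\pa_t^2\varphi+(|A|^2+\Ric(\nu_E,\nu_E))\varphi
\end{equation}
up to terms quadratic in $\varphi$ and its derivatives. By \eqref{maxp} the time independent version holds for $g^-$, and for $g^+$ if $\Lambda=0$.

Assume that the lemma fails for $R=j\to\infty$. Rescale lengths by $1/r$ and time by $1/r^2$, and shift $t$ to $0$. A subsequence of the balls $D(p,r)$ converges to a minimal immersion in $\R^n$. By \eqref{super}, the lower relaxed limit $\underline g\in[0,\infty]$ of $g/a$ is a viscosity supersolution of $\pa_t\underline g=\Delta\underline g+|A|^2\underline g$. Moreover $\underline g\ge1$ on $D(p,1/8)$ for all positive times. By the strong maximum principle $\underline g>0$ for positive times, which proves (i).

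In case (ii) the limit is complete and two-sided, and it has Euclidean area growth by \eqref{density}. It is not flat, because $\rho(p)<2r$. By Theorem \ref{stable} (i) it contains a bounded domain, which we may take to contain $D(p,1)$, with a positive Dirichlet eigenfunction $\Delta\phi+|A|^2\phi=\lambda\phi$ and $\lambda>0$. Then $\underline g\ge c'e^{\lambda t}\phi$ for $t\ge1$ and some $c'>0$. So $\underline g>2$ on the closure of $D(p,1/8)$ at some finite time, which is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:proof}

The core of the proof is the next proposition, which says that the flow must move where $\rho$ is very small.

\begin{proposition}\label{key}
Fix $C_0>0$. Let $y\in\pa^*E$ be such that $\ell=\rho(y)$ lies in $[\frac12L^{-n-3},L^{-n-3}]$. Assume that $g^-\ge e^{-C_0L^{3/4}}$ on $D(y,\ell/2)$, and that the same holds for $g^+$ if $\Lambda=0$. If $\eps$ is small enough, then $g(\cdot,\tau)\ge\eps^{1/4}$ on $D(y,\ell/8)$.
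\end{proposition}

\begin{proof}
Suppose that along a sequence $\eps\to0$ there are points $p\in D(y,\ell/8)$ with $g(p,\tau)<\eps^{1/4}$. We will show that $\rho(y)\ge2\ell$. We pass to subsequences without mention.

We use normal coordinates at $(y,0)\in N\times\R$, rescale lengths by $1/\ell$ and time by $1/\ell^2$, and keep the notation for $\hat u$, $\Sigma_t$, $h$, $w$ and $g$. On $B_{L^2}$ the metric tends to the Euclidean one. The forcing becomes $f\ell\to0$, the mean curvature of $\hat\Gamma=\Gamma\times\R$ becomes $\Lambda\ell$, and $|w|\le3L$ by \eqref{bounds}. We split the argument into five steps.

\medskip

\textbf{Step 1:} We find a long time interval on which the flow is everywhere close to parallel hyperplanes.

The volume element is $h\,\d\Ha^n\d t$, and $h=f\ell-\Div\nu$. By the divergence theorem and the area bound, the integral of $h+h^2$ over $\Sigma_t\cap B_{L^2}$ and over the rescaled interval $[\tau/2,\tau]$ is at most $CL^{2n+2}$. This interval has length at least $L^{2n+5}$. Hence it contains an interval $I=[t_*,t_*+L^2]$ with
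\begin{equation}\label{quiet}
\int_I\int_{\Sigma_t\cap B_{L^2}}(h+h^2)\,\d\Ha^n\d t\le C/L .
\end{equation}

Translate any sequence of points of $B_{L^2/2}$ to the origin. For a fixed test function $\phi$, the derivative of $\int_{\Sigma_t}\phi$ is bounded by a constant times $\int_{\Sigma_t\cap B_{L^2}}(h+h^2)$. So the area measures converge, uniformly for $t\in I$, to one limit measure. Apart from a vanishing fraction of $I$ we have $\int_{\Sigma_t\cap B_{L^2}}h^2\to0$. By Allard's compactness theorem the limit measure is therefore the weight of a stationary integral varifold $\W$, and at such times $\Sigma_t\to\W$ as varifolds. Since $\la\nu,\pa_z\ra=-\sigma h/\ell$, the varifold $\W$ is invariant in the $z$ direction.

By \eqref{jacobi} and an integration by parts,
\[
\frac{\d}{\d t}\int_{\Sigma_t}w\phi^2\ge\int_{\Sigma_t}|A|^2\phi^2-|\nabla\phi|^2\;-\;C_\phi\Big(\ell^2+L\int_{\Sigma_t\cap B_{L^2}}(h+h^2)\Big).
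\]
We average over $[t_*+1,t_*+L^2]$. Since $|w|\le3L$, the left hand side contributes $O(1/L)$. Thus there are times at which $\int_{\Sigma_t}|A|^2\phi^2-|\nabla\phi|^2+L\int_{\Sigma_t\cap B_{L^2}}h^2\le o(1)$. Lemma \ref{planes} now shows that $\W$ is supported on finitely many parallel hyperplanes. The sets $\Sigma_t$ converge to these locally in the Hausdorff sense, uniformly for $t\in[t_*+1,t_*+L^2]$.

\medskip

\textbf{Step 2:} We prove that the flow is almost parallel to these hyperplanes wherever it is slow.

For a point $X$ with $\hat u(X)\in I$, let $e(X)$ be a unit vector minimizing $\int_I\int_{\Sigma_t\cap B_1(X)}(1-\la\nu,e\ra^2)$. By Step 1 it converges, up to sign, to the normal of the limit hyperplanes. Put $k=1/(30n)$, and call $X$ \emph{bad} if
\[
h(X)\le k^2\qquad\text{and}\qquad \sqrt{1-\la\nu(X),e(X)\ra^2}\ge3k .
\]
Let $X\in B_{L^2/2}$ be bad, with $t_X=\hat u(X)\in[t_*+3,t_*+L^2]$. We claim that, for small $\eps$, there is a bad point $X'$ with
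\begin{equation}\label{chain}
|X'-X|\le1,\qquad 0\le t_X-\hat u(X')\le1,\qquad h(X')\le h(X)/2 .
\end{equation}

It suffices to prove this along a sequence of points $X$ as in Step 1. Let $e=e(X)$, and let $x_e$ be the coordinate in this direction, with $x_e(X)=0$. In $B_2(X)$ we keep only the part of the flow which is close to the limit hyperplane through $X$. It has no boundary in $B_2(X)$ and lies in $\{|x_e|\le\eta\}$ with $\eta\to0$.

Let $\vartheta=\la\nu,e/|e|\ra$ and $\beta=\sqrt{1-\vartheta^2}$, and let $\lambda$ be the largest modulus of a principal curvature. Then
\[
\Box\vartheta=|A|^2\vartheta+o(1)(1+|A|),\qquad|\nabla\vartheta|\le\lambda\beta+o(1),\qquad\beta\,\Box\beta=-\vartheta\,\Box\vartheta+\frac{|\nabla\vartheta|^2}{\beta^2}.
\]
Moreover $\lambda^2\le(1-\frac1{2n})|A|^2+CH^2$ by the Cauchy--Schwarz inequality. Hence
\begin{equation}\label{tilt}
\Box\beta\le(\beta-10k)|A|^2+C\qquad\text{on } \{\beta\ge k,\ h\le1\}.
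\end{equation}
Let $\chi=|\cdot-X|^2+t_X-t$ and $\theta=1-4k$. On the set $\{\chi\le1,\ t\le t_X\}$ consider
\[
\Psi=\beta-2k+k\,x_e^2/\eta^2-4k\chi,\qquad q=\Psi\,h^{-\theta}e^{-B\chi},
\]
where $e^{B}=2/k$. We have $\Psi\le1$ and $\Psi(X)\ge k$. So at a maximum point $X'$ of $q$ it holds that $\Psi>0$, $\beta>k$ and
\begin{equation}\label{atmax}
h(X')^\theta\le k^{-1}e^{-B\chi}h(X)^\theta\le1 .
\end{equation}
At this point $\beta-10k\le\Psi-4k\le\theta\Psi$, $\Box x_e^2\le-k^2$ and $|\Box\chi|\le C$. So \eqref{tilt} gives $\Box\Psi\le\theta|A|^2\Psi+C-k^3/\eta^2$.

Assume that $\chi(X')<1$. Then $\nabla\log\Psi=\theta\nabla w+B\nabla\chi$, and since $\theta<1$ we get $|\nabla\log\Psi|^2\le\theta|\nabla w|^2+C$. With \eqref{jacobi} this yields
\[
0\le\Box\log q=\frac{\Box\Psi}{\Psi}+|\nabla\log\Psi|^2-\theta\,\Box w-B\,\Box\chi\le C-\frac{k^3}{\eta^2},
\]
which is false for small $\eta$. Thus $\chi(X')=1$. Then $\Psi>0$ gives $\beta(X')>5k$, and \eqref{atmax} gives $h(X')\le h(X)/2$. Since $e(X')=\pm e+o(1)$, the point $X'$ is bad, and \eqref{chain} follows.

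Because $h\ge e^{-3L}$, we cannot iterate \eqref{chain} more than $5L$ times. Therefore there is no bad point $X\in B_L$ with $\hat u(X)$ in the second half of $I$.

\medskip

\textbf{Step 3:} We show that the flow has a smooth sheet next to $p$.

Let $t_1=t_*+\frac34L^2$, and let $X_1\in\Sigma_{t_1}$ be the point at height $g(p,t_1)$ above $(p,0)$. We use coordinates $(x',x_e)$ centered at $X_1$, in which the limit hyperplane through $X_1$ is $\{x_e=0\}$. Since $|\nabla\hat u|=1/h$, Step 2 gives
\begin{equation}\label{cone}
|\nabla'\hat u|\le|\pa_e\hat u|+C
\end{equation}
at all points of $B_{300}$ where $\hat u$ lies in the second half of $I$. For $|x'|\le200$ we solve
\[
\frac{\d Y}{\d s}=-\frac{(x'\cdot\nabla'\hat u)\,\pa_e\hat u}{1+(\pa_e\hat u)^2}\,(sx',Y),\qquad s\in[0,1].
\]
The derivative of $\hat u(sx',Y)$ is $(x'\cdot\nabla'\hat u)/(1+(\pa_e\hat u)^2)$. By \eqref{cone} it is bounded by a constant $C_1\ge10$.

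Let $(b_1,b_2)$ be the component of $\{b:|\hat u(0,b)-t_1|<2C_1\}$ which contains $0$. Along the solutions starting from $[b_1,b_2]$ we have $|\hat u-t_1|\le3C_1$. By Step 1 they stay $o(1)$-close to $\{x_e=0\}$, so they exist up to $s=1$. The end values of the solutions starting from $b_1$ and $b_2$ are smooth functions $Y_1(x')<Y_2(x')$. Let $\Omega$ be the region between their graphs. Then $|\hat u-t_1|\le3C_1$ in $\Omega$ and $|\hat u-t_1|\ge C_1$ on the two graphs. So for $|t-t_1|<10$ the sets $S_t=\Sigma_t\cap\Omega$ form a smooth flow without boundary in $\{|x'|<200\}$. By \eqref{quiet} and the constancy theorem, its area measures converge to a constant multiple of the flat disk $B'=B_{200}\cap\{x_e=0\}$.

We check that this multiple is at most one. Take a time $t$ at which $\Sigma_t$ converges as a varifold, so that the horizontal part $\nu'$ of the normal satisfies $\int_{S_t}|\nu'|\to0$. Let $F=\Omega\cap\{\hat u<t\}$. If $F$ is adjacent to both graphs, put $F'=\Omega$. If it is adjacent to neither, put $F'=\emptyset$. Otherwise let $F'$ be obtained by replacing each vertical section of $F$ with an interval of the same length attached to the graph adjacent to $F$. In all cases $F'=F$ near both graphs, and
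\[
P(F';\Omega)\le\Ha^n(B')+\int_{S_t}|\nu'|+o(1).
\]
The lateral boundary of $\Omega$ has area $o(1)$, and $\int_\Omega|\Div\nu|\to0$ by \eqref{quiet}. The divergence theorem for $\nu$ on $F$ and on $F'$ therefore gives $\Ha^n(S_t)\le P(F';\Omega)+o(1)\le\Ha^n(B')+o(1)$.

By White's theorem $S_t$ converges smoothly to $\{x_e=0\}$ in $B_{100}$. Write $S=S_{t_1}$. The sheet $M=D(p,3/4)\times(-1,1)$ of $\hat\Gamma$ has bounded curvature, is disjoint from $S$, and passes within $\eps^{1/4}/\ell$ of it. By the strong maximum principle its limit lies in the same hyperplane. Since $X_1$ is the first point above $(p,0)$ with $\hat u=t_1$, we have $\nu(X_1)=\nu_E(p)+o(1)$. We call this direction \emph{up}, so that $M$ lies below $S$.

For $t\in[t_1,t_1+2]$ the sheet $S_t$ crosses the normal geodesic from $(p,0)$ at height $g(p,t)<\eps^{1/4}/\ell$. So $h\le 2\eps^{1/4}/\ell$ at the crossing point for some $t\in[t_1+1,t_1+2]$. The parabolic Harnack inequality for \eqref{jacobi} now gives
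\begin{equation}\label{HS}
|H_S-\Lambda\ell|\le\delta:=\eps^{1/5}\qquad\text{on } S\cap B_{50}.
\end{equation}
By the elliptic Harnack inequality for the difference of the two graphs, $M$ is within $C\delta$ of $S$ in $B_{1/2}$.

\medskip

\textbf{Step 4:} We prove that the part of $\hat\Gamma$ just below $S$ is separated from the rest.

Recall that $\hat\Gamma$ does not meet $S$. In this step and the next we consider only the part of $\hat\Gamma\cap B_{40}$ below $S$, and we denote its area measure by $\mu$. Let $s$ be the distance to $S$. By \eqref{HS} its ambient Laplacian is $-\Lambda\ell+O(s+\delta)$, and $\nabla^2s(\nu_E,\nu_E)=O(|\nabla_\tau s|^2)$. So \eqref{critical} gives, in the weak sense on $\{s<1\}$,
\begin{equation}\label{laps}
\Delta_{\hat\Gamma}s=-\Lambda\ell\,(1+\la\nu_E,\nabla s\ra)+O(s+\delta+|\nabla_\tau s|^2).
\end{equation}
The first term is non-positive. Hence $\omega=-\log(s+\delta)$ satisfies $\Delta_{\hat\Gamma}\omega\ge\frac12|\nabla_\tau\omega|^2-C$ on $\{\omega\ge L^{1/2}\}$. We test this with $\phi^2\gamma(\omega)$, where $\gamma\ge0$ is Lipschitz, vanishes below $L^{1/2}$ and satisfies $\gamma'\ge-\gamma/4$. The result is
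\begin{equation}\label{cacc}
\int\gamma(\omega)\phi^2|\nabla_\tau\omega|^2\,\d\mu\le C\int\gamma(\omega)(\phi^2+|\nabla\phi|^2)\,\d\mu .
\end{equation}
In particular, $|\nabla_\tau\omega|^2$ has bounded integral over $B_{30}\cap\{\omega\ge L^{4/5}\}$.

By the end of Step 3 and the assumption on $g^-$, the function $\omega$ omits $[L^{4/5},L/6]$ on $\hat\Gamma\cap B_{1/4}$. Let $\psi$ be a cutoff function supported in this interval, equal to one on $J_0=[2L^{4/5},L/7]$, with $|\psi'|\le CL^{-4/5}$. The varifold $\hat\Gamma$ with weight $\psi(\omega)$ has first variation $o(1)$ in $B_{30}$. Its limit is supported in $\{x_e=0\}$ and vanishes in $B_{1/4}$, so it is zero by the constancy theorem. Thus
\begin{equation}\label{start}
\mu(B_{20}\cap\{\omega\in J_0\})\to0 .
\end{equation}

We improve this by a De Giorgi iteration. Put $m_j=m_0(1+1/n)^j$ with a large constant $m_0$, and $r_j=10+10\cdot2^{-j}$. If $J_j=[a,b]$, let $J_{j+1}=[a+2,b-4m_j-1]$. Set $Q_j=\mu(B_{r_j}\cap\{\omega\in J_j\})$. In \eqref{cacc} we take $\gamma$ equal to zero below $a$, linear on $[a,a+1]$, equal to one on $[a+1,b-4m_j]$, and equal to $e^{-(\omega-b+4m_j)/4}$ afterwards. With a cutoff function $\phi$ between $B_{r_{j+1}}$ and $B_{r_j}$ we obtain
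\[
\int_{\{a+1\le\omega\le b-4m_j\}}\phi^2|\nabla_\tau\omega|^2\,\d\mu\le C4^j(Q_j+e^{-m_j}).
\]
The Michael--Simon inequality for the function $\phi^2(1-\dist(\omega,J_{j+1}))_+$ then gives
\[
Q_{j+1}^{(n-1)/n}\le C4^j(Q_j+e^{-m_j}).
\]
Since $n/(n-1)>1+1/n$, for $m_0$ large we get $Q_j\le e^{-m_j}$ by induction, starting from \eqref{start}. We stop at the first $j$ with $m_j\ge c_1L$, where $c_1=1/(200n)$. Then $j\le C\log L$ and $\sum_{i<j}4m_i\le8nc_1L$, so $J_j\supset[3L^{4/5},L/14]$.

Let $\omega_*=c_1L/(2n)$. Suppose that some point of $\hat\Gamma\cap B_9$ has $\omega=\omega_*$. Then \eqref{density}, in the ball of radius $e^{-\omega_*}/4$ around it, gives $Q_j\ge ce^{-c_1L/2}$. This contradicts $Q_j\le e^{-c_1L}$. Therefore
\[
\Gamma_1=\{X\in\hat\Gamma\cap B_9: X\text{ lies below } S\text{ and }\omega(X)>\omega_*\}
\]
is open and closed in $\hat\Gamma\cap B_9$.

\medskip

\textbf{Step 5:} We conclude that $\Gamma_1$ is smooth.

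The sets $\Gamma_1$ contain $M\cap B_{1/2}$ and have mean curvature $\Lambda\ell\to0$. So they converge as varifolds to $\{x_e=0\}$ with a constant multiplicity $m\ge1$. If $\Lambda=0$, the assumptions on $g^+$ and $g^-$ show that $\Gamma_1=M$ in $B_{1/4}$, so $m=1$.

If $\Lambda>0$, we test \eqref{laps} on $\Gamma_1$ with a cutoff function. Since $|\nabla_\tau s|\le e^{-\omega_*}|\nabla_\tau\omega|$ there, we get
\[
\Lambda\ell\int_{\Gamma_1\cap B_8}(1+\la\nu_E,\nabla s\ra)\,\d\mu\le Ce^{-\omega_*}=o(\ell).
\]
So $\nu_E$ converges in measure to the upward unit vector. Vertical lines enter and leave $E\times\R$ alternately, so the integral of the vertical component of $\nu_E$ over the part of $\Gamma_1$ above a disk is at most the area of the disk, up to $o(1)$. Again $m=1$.

By Allard's theorem and elliptic estimates, $\Gamma_1\cap B_5$ is a smooth graph which converges smoothly to the hyperplane. It is open in $\hat\Gamma$ and contains $(y,0)$. In the original scale this gives $\rho(y)\ge2\ell$, which is the desired contradiction.
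\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix a compact set $\K\subset\Gamma_0\cap\pa^*E$ whose relative interior $\K^\circ$ satisfies $\Ha^{n-1}(\Gamma_0\setminus\K^\circ)\le\eta_0$. The small number $\eta_0$ is chosen in Step 3 and does not depend on $\eps$. The proof has four steps.

\medskip

\textbf{Step 1:} We prove that
\begin{equation}\label{step1}
g(\cdot,2\tau)\ge\eps^{1/3}\qquad\text{on }\K .
\end{equation}

Let $M$ be one of the finitely many components of $\pa^*E$ which meet $\K$. It is not compact, since $\Gamma_0$ is connected and contains a singular point. If $M$ were complete, its unit intrinsic balls would have area at least $c$ by the Michael--Simon inequality, and $M$ would have infinite area. So $M$ contains a curve of finite length which starts in $\K$ and leaves every compact subset of $M$. Along it $\rho\to0$. Let $p_0$ be its first point with $\rho(p_0)=L^{-3/4}$.

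Suppose that $p_i$ has been chosen, and write $r=\rho(p_i)$. We stop if $r\le L^{-n-3}$, or if $\rho\ge r/2$ on $D(p_i,Rr)$. Otherwise we let $p_{i+1}$ be a nearest point with $\rho=r/2$. It is joined to $p_i$ by a curve of length at most $Rr$ on which $\rho\ge r/2$. The process ends at a point $y$ after at most $C\log L$ steps.

We apply Lemma \ref{harnack} (i) repeatedly along these curves, and along curves of bounded length in a fixed compact connected subset of $M$ containing $\K\cap M$. At most $CL^{3/4}$ applications carry a lower bound between $y$ and any point of $\K\cap M$, in either direction. This costs a factor $e^{-CL^{3/4}}$ and a time $CL^{-3/4}\le\tau$. In particular, since $g^\pm\ge c$ near $\K$, the assumptions on $g^\pm$ in Proposition \ref{key} hold at $y$.

We claim that $g(\cdot,\tau)\ge\eps^{1/4}$ on $D(y,\rho(y)/8)$. If $\rho(y)\le L^{-n-3}$, this is Proposition \ref{key}. Otherwise Lemma \ref{harnack} (ii) applies at $y$. By \eqref{bounds} we have $g(\cdot,\tau/2)\ge\eps^2$, and $CL$ doublings take a time $CL\cdot L^{-3/2}\le\tau/2$. This proves the claim, and carrying it back to $\K$ gives \eqref{step1}.

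\medskip

\textbf{Step 2:} We turn \eqref{step1} into a bound for the speed, namely
\begin{equation}\label{step2}
h\ge\eps^{1/2}\qquad\text{at the points above $\K$ where } 3\tau\le u\le8\tau .
\end{equation}
Here we work in a fixed tubular neighborhood of a compact neighborhood of $\K$ in $\pa^*E$. By \eqref{bounds}, $\{u\le30\tau\}\subset K_{C\sqrt\tau}$.

Fix an integer $m\ge2$. For $p$ near $\K$, consider on a small fixed ball $D(p,r_2)$ the function
\[
\varphi(p',t)=2\eps e^{Bt}+b\,(\dist^2(p,p')+Bt)^m .
\]
If $B$ is large and $b$ is small, depending on $m$, then the normal graph of $\varphi(\cdot,t+\sigma z)$ satisfies $V>-H+f$ for $0\le t+\sigma z\le30\tau$. The graph of $\varphi(\cdot,0)$ lies above $G$, and over $\pa D(p,r_2)$ the graph lies above $K_{C\sqrt\tau}$. By comparison, the set $\{u\le t\}$ has height at most $C_m(\eps+t^m)$ over $p$.

For $\eps^{1/m}\le t\le8\tau$ this height is $o(\sqrt t)$. We rescale by $1/\sqrt t$ and use \eqref{area} and White's theorem. It follows that at this scale, and for times in $[t/2,3t]$, the flow near $p$ is a single graph which converges smoothly to a hyperplane. Since $g(p,\eps^{1/m})\le C_m\eps$, the bound \eqref{step1} gives a time in $[\eps^{1/m},2\tau]$ at which $h\ge\eps^{1/3}$ above $p\in\K$. By the Harnack inequality for \eqref{jacobi}, passing from time $t$ to any time in $[\frac54t,2t]$ costs a factor which depends only on $n$. Thus $h\ge\eps^{1/3+C(n)/m}$ above $p$ for all times in $[3\tau,8\tau]$. A large $m$ gives \eqref{step2}.

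\medskip

\textbf{Step 3:} We extend the bound for the speed to all of $\Gamma_0$, by an argument in the style of Nash \cite{Nash}. We claim that
\begin{equation}\label{step3}
h\ge\eps^{2/3}\qquad\text{on }\U\cap\{6\tau\le u\le7\tau\}.
\end{equation}

For $t\in[4\tau,7\tau]$ we consider the part of $\Sigma_t$ in $\U\times[-L,L]$, which stays away from $\pa\U\times\R$. By \eqref{jacobi}, for $C$ large the function $\psi=(-L/2-w-Ct)_+$ satisfies $\Box\psi\le-|\nabla\psi|^2$ weakly. Also $\psi\le L$, and on the support of $\psi$ we have $h\le1$ and $|H|\le C$. By \eqref{step2} this support avoids the points above $\K$. So by \eqref{area} its area in each slab $\{|z-z_0|\le1\}$ is at most $C\eta_0$.

Let $\xi=(e^{-|z|}-\eps)_+$, so that $|\nabla\xi|\le\xi+\eps$, and put $Q(t)=\int_{\Sigma_t}\psi\xi^2$. We apply the Michael--Simon and H\"older inequalities to $\psi\xi^2$, with a partition of unity in $z$, and obtain
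\[
Q\le C\eta_0^{1/n}\Big(Q+1+\int_{\Sigma_t}|\nabla\psi|\xi^2\Big).
\]
Here $C$ does not depend on $\K$. We fix $\eta_0$ so that $C\eta_0^{1/n}\le1/2$. Then $Q^2\le C+C\int|\nabla\psi|^2\xi^2$, and therefore
\[
Q'\le-\frac12\int_{\Sigma_t}|\nabla\psi|^2\xi^2+CQ+C\le-cQ^2+C .
\]
It follows that $Q\le C/\tau$ on $[5\tau,7\tau]$, whatever the value of $Q(4\tau)$. Since $\psi$ is a subsolution of the heat equation, the weighted monotonicity formula \cite{Hui} at scale $\sqrt\tau$ gives
\[
\psi\le C\tau^{-1-n/2}\le CL^{9/10}\qquad\text{for } z=0,\ t\in[6\tau,7\tau].
\]
This implies \eqref{step3}.

\medskip

\textbf{Step 4:} We finish by iteration. By \eqref{step3} and $|\nabla u|\le1/h$, the set $\{u\ge7\tau\}$ has distance at least $\tau\eps^{2/3}\ge4\eps^{3/4}$ from $\Gamma_0$. So by Lemma \ref{comp} there is $\eps_0>0$, independent of the level $a$ in $Z_t=\{v(\cdot,t)\ge a\}$, such that for all $\eps\le\eps_0$ and $t\ge0$
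\begin{equation}\label{growth}
\dist(Z_t,\Gamma_0)\ge4\eps\quad\Longrightarrow\quad\dist\big(Z_{t+14|\log\eps|^{-1/5}},\Gamma_0\big)\ge4\eps^{3/4}.
\end{equation}
Fix a small $\eps$ and put $\eps_j=\eps^{(4/3)^j}$. For $j$ large we have $\dist(Z_0,\Gamma_0)\ge a\ge4\eps_j$. We apply \eqref{growth} with $\eps_j,\eps_{j-1},\dots,\eps_1$ in turn. The total time is at most
\[
14\sum_{i\ge1}|\log\eps_i|^{-1/5}=C_2|\log\eps|^{-1/5}.
\]
Together with \eqref{distmono} this gives $\dist(Z_t,\Gamma_0)\ge\eps$ at $t=C_2|\log\eps|^{-1/5}$. Letting $a\to0$, we conclude that $v(x,t)\le0$ whenever $t$ is small and $\dist(x,\Gamma_0)<e^{-(C_2/t)^5}$. This is the first claim of the theorem. If $\Lambda=0$, the same argument applies to $N\setminus E$ and gives $v(x,t)\ge0$ as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATW} F. Almgren, J. E. Taylor and L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).

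\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem{BP} G. Bellettini and M. Paolini, \emph{Two examples of fattening for the curvature flow with a driving force}, Rend. Lincei Mat. Appl. 5 (1994).

\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).

\bibitem{CDS} O. Chodosh, J. M. Daniels-Holgate and F. Schulze, \emph{Mean curvature flow from conical singularities}, Invent. Math. 238 (2024).

\bibitem{DM} M. G. Delgadino and F. Maggi, \emph{Alexandrov's theorem revisited}, Anal. PDE 12 (2019).

\bibitem{Ding} Q. Ding, \emph{Minimal cones and self-expanding solutions for mean curvature flows}, Math. Ann. 376 (2020).

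\bibitem{ES} L. C. Evans and J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).

\bibitem{FJM} N. Fusco, V. Julin and M. Morini, \emph{Stationary sets and asymptotic behavior of the mean curvature flow with forcing in the plane}, arXiv:2004.07734.

\bibitem{GK} R. Gulliver and Y. Koo, \emph{Sharp growth rate for generalized solutions evolving by mean curvature plus a forcing term}, J. Reine Angew. Math. 538 (2001).

\bibitem{HH} R. Haslhofer and O. Hershkovits, \emph{Singularities of mean convex level set flow in general ambient manifolds}, Adv. Math. 329 (2018).

\bibitem{Hui} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990). For the local and weighted forms see K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004, Chapter 4.

\bibitem{Hut} J. E. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. 35 (1986).

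\bibitem{Ilm92} T. Ilmanen, \emph{Generalized flow of sets by mean curvature on a manifold}, Indiana Univ. Math. J. 41 (1992).

\bibitem{Ilm94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994).

\bibitem{JN} V. Julin and J. Niinikoski, \emph{Stationary sets of the mean curvature flow with a forcing term}, arXiv:2011.13666.

\bibitem{LS} S. Luckhaus and T. Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{Mot} K. Motegi, \emph{Non-uniqueness of Brakke flows starting from minimal surfaces with singularities}, arXiv:2608.13531.

\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

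\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975).

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

\bibitem{ST} S. Stuvard and Y. Tonegawa, \emph{Dynamical instability of minimal surfaces at flat singular points}, arXiv:2008.13728.

\bibitem{TW} Y. Tonegawa and N. Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012).

\bibitem{Wang} Z. Wang, \emph{Mean convex smoothing of mean convex cones}, Geom. Funct. Anal. 34 (2024).

\bibitem{Wh00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).

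\bibitem{Wh05} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005).

\bibitem{Wh10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

\end{thebibliography}

\end{document}
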